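# Asymmetric solitary waves in a stably stratified channel

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study two-dimensional steady gravity waves in a continuously stratified ideal fluid between two rigid walls. In the Boussinesq approximation they solve
$$\Delta u+c^{-2}N^2(z-u)\,u=0,\qquad x\in\mathbb R,\ 0<z<D,$$
where $c$ is the speed and $N$ the buoyancy frequency. Supercritical solitary waves of elevation are known to be symmetric. We prove that the sign condition cannot be removed. For an open set of stable density profiles and supercritical speeds, the full Euler equations have infinitely many solitary waves with the same speed and no vertical axis of symmetry. There is no surface tension, no shear at infinity and no stagnation point. The waves are indexed by finite binary words, and they also exist in the Boussinesq approximation.

## 1. Introduction and main results

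### 1.1. Introduction and definitions

The exact theory of internal waves goes back to Dubreil-Jacotin [12] and Long [19]. In a frame moving with a wave of speed $c>0$, the velocity $\mathbf v$, density $\varrho$ and pressure $P$ in the channel $S=\mathbb R\times(0,D)$ satisfy
$$\begin{cases}\varrho(\mathbf v\cdot\nabla)\mathbf v+\nabla P=-g\varrho\,\mathbf e_2,\quad \operatorname{div}\mathbf v=0,\quad \mathbf v\cdot\nabla\varrho=0&\text{in }S,\\ \mathbf v\cdot\mathbf e_2=0&\text{on }\partial S,\\ (\mathbf v,\varrho)\to(-c\,\mathbf e_1,\rho(z))&\text{as }|x|\to\infty.\end{cases}\tag{1.1}$$
A *solitary wave* is a $C^1$ solution other than the uniform flow. It is *symmetric* if $\varrho(2x_0-x,z)\equiv\varrho(x,z)$ for some $x_0$. When the density contrast is small, one usually replaces (1.1) by the Boussinesq equation for the displacement $u$ of the streamlines,
$$-\Delta u=Q(z-u)\,u\ \text{ in }S,\qquad u=0\ \text{ on }\partial S,\qquad Q=N^2/c^2 .\tag{1.2}$$
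Solitary waves in a channel were studied by Benjamin [4], and exact solutions were constructed in [24, 7, 1, 17], among other works.

For a homogeneous irrotational fluid with a free surface, Craig and Sternberg [10] proved that every supercritical solitary wave is symmetric. Hur [15] treated flows with vorticity. For stratified fluids, symmetry was proved by Maia [20] in a channel and by Chen, Walsh and Wheeler [9] beneath a free surface. These two results use moving planes, and they assume that the wave is one of elevation:
$$\text{no streamline passes below its height at infinity.}\tag{1.3}$$
In a channel, (1.3) is a real restriction. Doak, Barros and Milewski [11] have computed many supercritical waves of (1.2) that change sign. The symmetry lost in their bifurcations is the reflection about mid-depth. To our knowledge it was not known whether a solitary wave of (1.1) or (1.2) can fail to have a vertical axis of symmetry.

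We show that it can. The known constructions of asymmetric or multi-pulse water waves rely on mechanisms that are absent here. Surface tension produces oscillating tails that lock pulses together [8, 21]. Kozlov and Lokharu [16] obtain non-symmetric waves from critical layers, and Wang, Yan and Zhou [26] obtain asymmetric periodic waves from concentrated vortices. For a supercritical flow in a channel, all the spatial eigenvalues at infinity are real.

We use two thin pycnoclines, one near each wall. The lower one carries humps of elevation and the upper one carries weaker humps of depression. The interaction of waves on two pycnoclines was modelled by Liu, Kubota and Ko [18]. We glue these humps by a Lyapunov–Schmidt reduction, as in [13]. The idea of obtaining solutions without symmetry from balanced configurations appears in the work of Traizet [23] on minimal surfaces and of Ao, Musso, Pacard and Wei [3] on elliptic equations.

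A *word* is a sequence $w=(w_0,\dots,w_n)\in\{0,1\}^{n+1}$ with $n\ge1$. It is a *palindrome* if it equals its reverse.

### 1.2. Hypotheses and main results

We require the stratification to be stable and the speed to be supercritical:
$$\rho>0,\quad \rho'<0\ \text{ on }[0,D],\qquad c^2>\max_{\eta\in H^1_0(0,D)\setminus\{0\}}\frac{g\int|\rho'|\eta^2}{\int\rho\,\eta'^2}.\tag{1.4}$$
The last condition says that the wave is faster than every linear wave.

**Theorem 1.1.** *Let $g,D>0$ and $\delta\in(0,1)$. There is a nonempty open set $\mathcal O\subset C^2([0,D])\times(0,\infty)$ of pairs $(\rho,c)$ satisfying (1.4) and $\rho(0)<(1+\delta)\rho(D)$, with the following property. For every $(\rho,c)\in\mathcal O$ and every word $w$, problem (1.1) has a solitary wave $(\mathbf v^w,\varrho^w,P^w)$ such that:*

*i) $|\mathbf v^w+c\,\mathbf e_1|\le\delta c$ in $S$, and the convergence in (1.1) is exponential;*

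*ii) waves given by different words are not translates of each other;*

*iii) the wave is not symmetric if $w$ is not a palindrome.*

Thus one density profile and one speed carry infinitely many asymmetric solitary waves. By i) the flow is nowhere close to stagnation. Since $\mathcal O$ is open, it contains real-analytic profiles, and no tuning of the speed is needed.

Theorem 1.1 follows from a result on the problem
$$-\Delta u=f(z,u)\ \text{ in }S,\qquad u=0\ \text{ on }\partial S,\tag{1.5}$$
which contains (1.2).

**Theorem 1.2.** *Let $\delta>0$. There are $D,\kappa>0$, $r\in(0,\frac14]$ and a nonnegative $Q\in C_c^\infty(\mathbb R)$ with the following property. Suppose that $f(z,0)=0$ and*
$$\|f-Q(z-u)u\|_{C^1([0,D]\times[-r,r])}\le\kappa .$$
*Then $-\partial_z^2-f_u(z,0)$ has a positive principal Dirichlet eigenvalue on $(0,D)$. For every word $w$, problem (1.5) has a solution $u^w\in C^2(\overline S)$ with $|u^w|<r$ and $|\nabla u^w|\le\delta$, and $u^w$, $\nabla u^w$ decay exponentially. Moreover:*

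*i) if $u^{w'}(x,z)\equiv u^w(x_0+x,z)$ for some $x_0$, then $w'=w$;*

*ii) if $u^{w'}(x,z)\equiv u^w(x_0-x,z)$ for some $x_0$, then $w'$ is the reverse of $w$.*

**Organization of the paper.** Section 2 computes the forces between humps and finds the configurations to be used. Section 3 constructs a single hump in a half-plane. Section 4 proves Theorem 1.2. Section 5 proves Theorem 1.1 and adds some remarks. A decay estimate is proved in the Appendix.

## 2. The balance of forces

### 2.1. An illustration

This subsection only describes the mechanism. Seen from the scale of the channel, a hump is a dipole placed on a wall. We give strength $1$ to the bottom dipoles and strength $-\theta$, with $\theta$ small, to those on the lid. Dipoles on the same wall attract, and dipoles on opposite walls repel.

Two bottom dipoles at distance $2L$ attract with a force of order $e^{-2L}$. A lid dipole halfway between them, which we call a *link*, repels each with a force of order $\theta e^{-L}$. These forces cancel when $e^{-L}\approx\theta$.

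A lid dipole directly above a bottom one, which we call a *cap*, is also in equilibrium. It changes the far field of the bottom dipole only by a relative amount $O(\theta)$. Caps can therefore be added or omitted freely along a chain. The word $(0,1)$ gives an asymmetric wave with four humps:

```
lid      -------------v----------v----
bottom   --^---------------------^----
```

### 2.2. Forces between dipoles

In the strip $S_1=\mathbb R\times(0,\pi)$, the Dirichlet Green function and the Poisson kernel are
$$\Gamma(Y,Y')=\frac1{4\pi}\log\Big(1+\frac{2\sin z\sin z'}{\cosh(x-x')-\cos(z-z')}\Big),\qquad \Pi(x,z)=\partial_{z'}\Gamma\big|_{Y'=0}=\frac1\pi\sum_{k\ge1}e^{-k|x|}\sin kz .$$
Let $Y_j\in\partial S_1$ be finitely many distinct *poles*, with abscissae $x_j$. Put $v_j=\Pi(x-x_j,z)$ for a bottom pole, $v_j=-\theta\,\Pi(x-x_j,\pi-z)$ for a lid pole, and $v=\sum v_j$.

A *cut* is a function $\chi\in C^\infty(\overline{S_1})$ with compactly supported gradient, which equals $0$ or $1$ near each pole. Define
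$$\mathcal F_\chi=\int_{S_1}\Big(v_x\nabla v\cdot\nabla\chi-\tfrac12|\nabla v|^2\chi_x\Big),\qquad A(s)=\frac{\cosh(s/2)}{4\sinh^3(s/2)},\qquad B(s)=\frac{\sinh(s/2)}{4\cosh^3(s/2)}.$$
The functions $A$ and $B$ are odd. For $s>0$ they equal $\sum k^2e^{-ks}$ and $\sum(-1)^{k+1}k^2e^{-ks}$.

**Lemma 2.1.** *We have $\pi\mathcal F_\chi=\sum F_{jk}$, summed over the pairs with $\chi(Y_j)=1$ and $\chi(Y_k)=0$. Here $F_{jk}$ equals $A(x_k-x_j)$ for two bottom poles, $\theta^2A(x_k-x_j)$ for two lid poles, and $-\theta B(x_k-x_j)$ otherwise.*

*Proof.* Away from the poles, the field $v_x\nabla v-\frac12|\nabla v|^2\mathbf e_1$ is divergence free and tangent to the walls. It decays exponentially. Hence $\mathcal F_\chi$ depends only on the values $\chi(Y_j)$, and it vanishes when these are all equal. Since $\mathcal F_\chi$ is quadratic in $v$, it suffices to treat two poles with $\chi(Y_j)=1$ and $\chi(Y_k)=0$.

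If $x_j<x_k$, take $\chi=\chi(x)$. Between the poles we can write $v=\sum_l(p_le^{lx}+p_l'e^{-lx})\sin lz$, and then
$$\mathcal F_\chi=\frac12\int_0^\pi(v_z^2-v_x^2)\,dz=\pi\sum_l l^2p_lp_l' .$$
The series for $\Pi$ gives the stated values. The case $x_j>x_k$ follows on replacing $\chi$ by $1-\chi$, and the case $x_j=x_k$ follows by continuity. ∎

### 2.3. The configurations attached to a word

Let $L=\log(1/\theta)\ge6$. Given a word $w$, consider parameters
$$\mathbf s=\big((\alpha_i,\beta_i)_{1\le i\le n},\,(\gamma_i)_{w_i=1}\big)$$
with all entries in $[-1,1]$. Set
$$b_0=0,\qquad t_i=b_{i-1}+L+\alpha_i,\qquad b_i=t_i+L+\beta_i .$$
The poles are the points $(b_i,0)$, the links $(t_i,\pi)$, and the caps $(b_i+\gamma_i,\pi)$ for $w_i=1$. Poles on the same wall are at least $4$ apart.

Fix a smooth $\chi_0$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. We use the cuts
$$\chi_i^-=\chi_0(x-t_i+3),\qquad \chi_i^+=\chi_0(x-t_i),\qquad \chi_i^0=\chi_0\big(|Y-(b_i+\gamma_i,\pi)|\big).\tag{2.1}$$
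Their gradients are supported at distance at least $1$ from all poles.

**Lemma 2.2.** *As $\theta\to0$, uniformly in $w$, $\mathbf s$ and $i$,*
$$\frac{\pi\mathcal F_{\chi_i^-}}{\theta^2}=e^{-\alpha_i}(e^{-\beta_i}-1)+O(\theta),\quad \frac{\pi\mathcal F_{\chi_i^+}}{\theta^2}=e^{-\beta_i}(e^{-\alpha_i}-1)+O(\theta),\quad \frac{\pi\mathcal F_{\chi_i^0}}{\theta}=B(\gamma_i)+O(\theta^2).$$

*Proof.* For $s\ge1$, both $A(s)$ and $B(s)$ equal $e^{-s}(1+O(e^{-s}))$. Let $\mu_j=1$ for a bottom pole and $\mu_j=\theta$ for a lid pole, and put $e_j=\mu_je^{-|x_j-t_i|}$. A pair separated by $\chi_i^\pm$ satisfies $|F_{jk}|\le Ce_je_k$.

The three poles at $b_{i-1},t_i,b_i$ have $e_j=O(\theta)$. The remaining $e_j$ are bounded by geometric series with sum $O(\theta^2)$. Hence
$$\pi\mathcal F_{\chi_i^-}=A(2L+\alpha_i+\beta_i)-\theta B(L+\alpha_i)+O(\theta^3).$$
The same holds for $\chi_i^+$ with $\alpha_i$ and $\beta_i$ exchanged.

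For $\chi_i^0$, the pole $(b_i,0)$ contributes $\theta B(\gamma_i)$. The others contribute at most $C\theta\sum\mu_ke^{-|x_k-b_i|}=O(\theta^3)$. ∎

We now fix $\theta$ so small that, for some $\nu>0$ independent of $w$,
$$\mp\mathcal F_{\chi_i^-}\ge\nu\ \text{ if }\beta_i=\pm1,\qquad \mp\mathcal F_{\chi_i^+}\ge\nu\ \text{ if }\alpha_i=\pm1,\qquad \pm\mathcal F_{\chi_i^0}\ge\nu\ \text{ if }\gamma_i=\pm1.\tag{2.2}$$

## 3. The wave in a half-plane

### 3.1. The stratification

Let $\Sigma_0=\mathbb R\times[0,1]$. For $h\in L^\infty(\Sigma_0)$, let $G[h]$ be its integral against the Green function of the upper half-plane,
$$G(X,X')=\frac1{4\pi}\log\Big(1+\frac{4zz'}{|X-X'|^2}\Big),\qquad \int_{\mathbb R}G\,dx'=\min(z,z').$$
Fix a smooth concave $\phi$ with $\phi=2z$ on $[0,\frac14]$ and $\phi=1$ on $[\frac34,\infty)$. Then $q_0=-\phi''/\phi$ is nonnegative and supported in $[\frac14,\frac34]$, and we extend it by zero. Put
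$$a_1=\int q_0\phi^2>0,\qquad a_2=-\int q_0'\phi^3=\frac32\int\phi'^3>0,\qquad q=\Big(1-\frac\varepsilon{a_1}\Big)q_0,$$
where $0<\varepsilon<a_1$. For $y\in H^1(0,1)$ with $y(0)=0$,
$$E_0(y):=\int_0^1(y'^2-q_0y^2)=\int_0^1\phi^2\big((y/\phi)'\big)^2\ge0.\tag{3.1}$$

**Lemma 3.1.** *There are $\tau,C>0$, depending on $\varepsilon$, such that:*

*i) the operator $y\mapsto G[(q+\tau)y]$ has spectral radius less than $1$ on $L^\infty(\Sigma_0)$;*

*ii) if $\omega$ is a finite, possibly empty, sum of translates of $(1+|x|)^{-2}$, if $M\ge0$, and if $0\le y\in L^\infty(\Sigma_0)$ satisfies $y\le G[(q+\tau)y+\omega]+M$, then $y\le C(\omega+M)$.*

The proof is in the Appendix.

### 3.2. Existence and nondegeneracy

Small waves in a deep fluid are close to the Benjamin–Ono soliton [5], and exact solutions of this kind were obtained by Amick [2] and Sun [22]. We also need nondegeneracy, so we give a proof. It uses the following result of [6]; see also [14]. *The function $R=2/(1+x^2)$ solves $|\partial_x|R+R=R^2$, and the kernel of $|\partial_x|+1-2R$ in $L^2(\mathbb R)$ is spanned by $R'$.*

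**Proposition 3.2.** *For small $\varepsilon$ there is a smooth nonzero solution of $U=G[q(z-U)U]$ with $|U|\le C\varepsilon$, where $C$ does not depend on $\varepsilon$. Put $V=\partial_u\big(q(z-u)u\big)|_{u=U}$. Then:*

*i) $|U|+|U_x|\le C_\varepsilon(1+|x|)^{-2}$ on $\Sigma_0$;*

*ii) the solutions $\varphi\in L^\infty(\Sigma_0)$ of $\varphi=G[V\varphi]$ are the multiples of $U_x$;*

*iii) $m:=\int_{\Sigma_0}z\,q(z-U)U>0$.*

*Proof.* After a Fourier transform in $x$, the equation $y=G[qy+h]$ on $\Sigma_0$ becomes
$$-y''+k^2y-qy=h,\qquad y(0)=0,\qquad y'(1)+|k|y(1)=0 .$$
Denote the solution by $T(k)h$, and the product in $L^2(0,1)$ by $\langle\cdot,\cdot\rangle$.

**Claim.** Uniformly for $k\in\mathbb R$ and small $\varepsilon$,
$$\Big\|T(k)h-\frac{\langle h,\phi\rangle}{\varepsilon+|k|}\,\phi\Big\|_{H^1(0,1)}\le C\|h\|_{L^2(0,1)}.\tag{3.2}$$

We first use the claim. On $\Sigma_0$ put $U=\varepsilon W(\varepsilon x,z)$. The equation becomes
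$$W=\mathcal M_\varepsilon(W):=\varepsilon T(-i\varepsilon\partial_x)N_\varepsilon(W),\qquad N_\varepsilon(W)=-W^2\int_0^1q'(z-t\varepsilon W)\,dt .$$
We work in $\mathcal H=H^1(\mathbb R;H^1(0,1))$, which embeds in the continuous functions vanishing at infinity. The map $N_\varepsilon$ is $C^1$ from $\mathcal H$ to $H^1(\mathbb R;L^2(0,1))$, and it converges to $-q_0'W^2$ in $C^1$ on bounded sets. By (3.2), $\mathcal M_\varepsilon$ converges in the same sense to
$$\mathcal M_0(W)=\phi\,(1+|\partial_x|)^{-1}\langle-q_0'W^2,\phi\rangle .$$

The function $W_0=R(x)\phi(z)/a_2$ is a fixed point of $\mathcal M_0$. The operator $D\mathcal M_0(W_0)$ is compact, and the kernel of $I-D\mathcal M_0(W_0)$ is spanned by the odd function $R'\phi$. The implicit function theorem, applied to functions even in $x$, gives fixed points $W_\varepsilon\to W_0$. The dimension of the kernel of a Fredholm operator is upper semicontinuous. So the kernel of $I-D\mathcal M_\varepsilon(W_\varepsilon)$ in $\mathcal H$ has dimension at most one.

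We extend $U$ to the half-plane by its equation. Then $|U|\le C\varepsilon<\frac14$, so $q(z-U)$ vanishes outside $\Sigma_0$ and $-\Delta U=q(z-U)U$. Hence $U$ is smooth with bounded derivatives, and $U_x=G[VU_x]$.

For large $|x|$, both $q(z-U)$ and $|V|$ are at most $q+\tau$. By Lemma 3.1, $U$ and every bounded solution of $\varphi=G[V\varphi]$ are $O((1+|x|)^{-2})$. This gives i). By elliptic estimates such a $\varphi$ lies in $H^2(\Sigma_0)\subset\mathcal H$, and ii) follows.

Integrating the equation in $x$ and using (3.2) at $k=0$, we get
$$m=\int U(x,1)\,dx=\Big(\varepsilon T(0)\int N_\varepsilon(W_\varepsilon)\,dx\Big)(1)\longrightarrow\frac1{a_2}\int R^2>0 .$$
This proves iii).

It remains to prove the claim. The quadratic form of the boundary value problem is $E_0+E_1$, where
$$E_1(y)=\int_0^1\Big(\frac{\varepsilon}{a_1}q_0+k^2\Big)y^2+|k|\,y(1)^2 .$$
By (3.1), $E_0$ vanishes only on the multiples of $\phi$. By compactness, $E_0(y)+|y(1)|^2$ is coercive in $H^1$. This proves (3.2) for $|k|\ge k_0$, for any fixed $k_0>0$.

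For $|k|\le k_0$, put $\Lambda=\varepsilon+|k|$. The form $E_1$ has norm $O(\Lambda)$, and $E_1(\phi)=\Lambda+O(\Lambda^2)$. Write $T(k)h=t\phi+y^\perp$ with $y^\perp(1)=0$. Testing with $y^\perp$ and with $\phi$ gives
$$\|y^\perp\|_{H^1}\le C(\|h\|+\Lambda|t|),\qquad \Lambda t=\langle h,\phi\rangle+O\big(\Lambda^2|t|+\Lambda\|y^\perp\|_{H^1}\big).$$
For small $\Lambda$ these imply $\Lambda|t|+\|y^\perp\|_{H^1}\le C\|h\|$, and then $t=\langle h,\phi\rangle/\Lambda+O(\|h\|)$. ∎

## 4. The waves in a deep channel

### 4.1. The approximate solution

Put $\ell=\sqrt\theta$, $r=\ell/4$ and $D=\pi d$, with $d$ large. Define
$$Q(z)=q(z)+\ell^{-2}q\Big(\frac{D-z}{\ell}\Big),\qquad f_0(z,u)=Q(z-u)u .$$
For $|u|\le r$, the function $f_0$ vanishes outside the union $\Sigma$ of the layers $\Sigma_-=\Sigma_0$ and $\Sigma_+=\mathbb R\times[D-\ell,D]$. The change of variables $(x,z,u)\mapsto(x/\ell,(D-z)/\ell,-u/\ell)$ turns the problem near the lid into the one near the bottom. Section 3 therefore applies to both layers.

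The parameters are fixed in the order $\theta,\varepsilon,d,\kappa$. All estimates below are uniform in $w$, $\mathbf s$ and $f$. Constants may depend on $\theta$ and $\varepsilon$, but not on $d$ unless this is indicated.

The Green function of $S$ is $G_d(X,X')=\Gamma(X/d,X'/d)$. On $\Sigma\times\Sigma$, let $G_\infty$ be the Green function of the corresponding half-plane when both points lie in the same layer, and zero otherwise. Within one layer $G_d\le G_\infty$, by the maximum principle. Also
$$\int G_d\,dx'=\min(z,z')\Big(1-\frac{\max(z,z')}{D}\Big).$$
These two facts give the operator bounds
$$\|G_d-G_\infty\|_{L^\infty(\Sigma)\to L^\infty(\Sigma)}\le\frac Cd,\qquad \|G_d\|_{L^\infty(\Sigma)\to L^\infty(S)}\le1,\qquad \|G_d\|_{L^\infty(S)\to L^\infty(S)}\le Cd^2.\tag{4.1}$$
For points in opposite layers, the formula for $\Gamma$ gives
$$G_d(X,X')\le Cd^{-2}e^{-|x-x'|/d}.\tag{4.2}$$

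Take a configuration from Section 2.3 and put $\xi_j=dx_j$. On the layer of the $j$-th pole, define
$$U_j=U(x-\xi_j,z)\quad\text{or}\quad U_j=-\ell\,U\Big(\frac{x-\xi_j}{\ell},\frac{D-z}{\ell}\Big),$$
for a bottom pole or a lid pole respectively. Set $U_j=0$ on the other layer. With $h_j=f_0(z,U_j)$ we have $U_j=G_\infty[h_j]$, and
$$\int z\,h_j=m\ \text{ (bottom pole)},\qquad \int(D-z)\,h_j=-\theta m\ \text{ (lid pole)}.\tag{4.3}$$
Fix $Z\in C_c^\infty(\mathbb R\times(0,1))$ with $\int ZU_x=1$. Let $Z_j$ be its corresponding copies, normalized by $\int Z_j\,\partial_xU_j=1$.

Our approximate solution is $\bar u=G_d[\sum h_j]$. At each point of $\Sigma$, all the $|U_j|$ but one have a sum $O(d^{-2})$. By (4.1),
$$\bar u=\sum U_j+O(1/d)\quad\text{and}\quad f_0(z,\bar u)=\sum h_j+O(1/d)\qquad\text{on }\Sigma.\tag{4.4}$$
Moreover $|\bar u|\le C_0\varepsilon$ in $S$ for large $d$, with $C_0$ independent of $\varepsilon$. We require $C_0\varepsilon<r/2$.

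### 4.2. The reduction

Let $C_0(\overline S)$ be the space of continuous functions vanishing at infinity, with the supremum norm.

**Proposition 4.1.** *Let $d$ be large, $f(z,0)=0$ and $\|f-f_0\|_{C^1}\le d^{-3}$. There are $u\in C_0(\overline S)$ and numbers $\lambda_j$, depending continuously on $\mathbf s$, such that*
$$u=G_d\Big[f(z,u)+\sum\lambda_jZ_j\Big],\qquad \|u-\bar u\|_\infty+\max|\lambda_j|\le C/d.\tag{4.5}$$
*If $u^0$ is the solution for $f=f_0$, then $\|u-u^0\|_{C^1}\le C(d)\|f-f_0\|_{C^1}$.*

*Proof.* Put $V_d=\partial_uf_0(z,\bar u)$, which is supported in $\Sigma$.

**Claim.** For large $d$ and $y\in C_0(\overline S)$, the problem
$$\varphi-G_d\Big[V_d\varphi+\sum\lambda_jZ_j\Big]=y,\qquad \int Z_j\varphi=0\ \text{ for all }j\tag{4.6}$$
has a unique solution with $\varphi\in C_0(\overline S)$, and $\|\varphi\|_\infty+\max|\lambda_j|\le C\|y\|_\infty$.

Assume the claim. With $u=\bar u+\varphi$, we solve (4.6) for
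$$y=G_d\Big[f_0(z,\bar u)-\sum h_j\Big]+G_d\big[f_0(z,u)-f_0(z,\bar u)-V_d\varphi\big]+G_d\big[(f-f_0)(z,u)\big].$$
The first two sources are supported in $\Sigma$. By (4.1) and (4.4), the first term is $O(1/d)$. The second is $O(\|\varphi\|^2_\infty)$, with Lipschitz constant $O(\|\varphi\|_\infty)$. The third has size and Lipschitz constant $O(d^2\|f-f_0\|_{C^1})=O(1/d)$.

We therefore have a contraction on a ball of radius $C/d$. All the data are norm-continuous in $\mathbf s$. The assertions follow from the dependence of the fixed point on parameters, together with local elliptic estimates for the $C^1$ bound.

We now prove the estimate in the claim. By (4.1), it suffices to bound $\varphi$ on $\Sigma$ and the $\lambda_j$. Suppose that, along a sequence of configurations with $d\to\infty$,
$$\|y\|_\infty\to0,\qquad \|\varphi\|_{L^\infty(\Sigma)}+\max|\lambda_j|=1 .$$
Then $\varphi=G_\infty[V_d\varphi+\sum\lambda_jZ_j]+o(1)$ uniformly on $\Sigma$.

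Choose any index $j=j(d)$ and translate by $\xi_j$. For a lid pole, also apply the change of variables of Section 4.1. The operator $G$ maps bounded sets to equicontinuous sets. So a subsequence converges locally uniformly to a bounded solution of
$$\varphi_\infty=G[V\varphi_\infty+\lambda_\infty Z],\qquad \int Z\varphi_\infty=0 .$$
Multiply by the integrable function $VU_x$ and integrate. Since $G$ is symmetric and $G[VU_x]=U_x$, we get $\lambda_\infty=0$. Proposition 3.2 ii) then gives $\varphi_\infty=0$.

The index $j$ was arbitrary. Hence $\max|\lambda_j|\to0$, and $\varphi\to0$ uniformly on the points of $\Sigma$ within any fixed distance of the points $dY_j$. If this distance is large, then $|V_d|\le Q+\tau$ on the rest of $\Sigma$. Thus
$$|\varphi|\le G_\infty[(Q+\tau)|\varphi|]+o(1).$$
Lemma 3.1 gives $\varphi\to0$ uniformly on $\Sigma$, a contradiction.

Finally, $I-G_dQ$ is invertible for large $d$. Indeed, on $\Sigma$ this follows from Lemma 3.1 i) and (4.1), and the equation then determines the solution in the rest of $S$. Since $V_d-Q$ vanishes at infinity, $G_d(V_d-Q)$ is compact. So (4.6) is a Fredholm problem of index zero, and the estimate implies solvability. ∎

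### 4.3. The forces

Let $u$ be given by Proposition 4.1, and put $F(z,u)=\int_0^uf(z,t)\,dt$. For $\chi\equiv1$ or one of the cuts (2.1), put $\chi_d=\chi(\cdot/d)$ and
$$\mathcal J_\chi=\int_S\Big(u_x\nabla u\cdot\nabla\chi_d-\big(\tfrac12|\nabla u|^2-F(z,u)\big)\partial_x\chi_d\Big).$$
By elliptic regularity, $u\in C^2(\overline S)$ and $\nabla u\to0$ at infinity. Multiply the equation by $\chi_du_x$, which vanishes on the walls, and integrate by parts. This gives
$$\mathcal J_\chi=\sum_{\chi(Y_j)=1}\lambda_j\int Z_ju_x,\qquad\text{where}\quad \int Z_ju_x=-\int u\,\partial_xZ_j=1+O(1/d).\tag{4.7}$$

**Proposition 4.2.** *For $f=f_0$ and the cuts (2.1), $d^3\mathcal J_\chi=m^2\mathcal F_\chi+o(1)$ as $d\to\infty$, uniformly in $w$, $\mathbf s$ and $\chi$.*

*Proof.* We have $u=G_d[h]$, where $h=f_0(z,u)+\sum\lambda_jZ_j$ is supported in $\Sigma$.

*Step 1: pointwise bounds.* Let $\omega_\pm$ be the sum of $(1+|x-\xi_j|)^{-2}$ over the poles of the layer $\Sigma_\pm$. By (4.4) and (4.5),
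$$|h|\le(Q+\tau)|u|+C\omega_\pm\qquad\text{on }\Sigma_\pm .$$
Let $M<\infty$ be the larger of the two numbers $\sup_{\Sigma_\pm}G_d[|h|\mathbf 1_{\Sigma_\mp}]$. Since $G_d\le G_\infty$ within a layer, Lemma 3.1 gives $|u|+|h|\le C(\omega_\pm+M)$ on $\Sigma_\pm$.

The integral of $\omega_\pm$ over any interval of length $d$ is bounded. So (4.2) gives $M\le Cd^{-2}(1+dM)$, that is, $M\le Cd^{-2}$.

Let $\mathcal C_j$ be the part of the layer of the $j$-th pole where $|x-\xi_j|\le d/2$. We have shown that
$$|u|+|h|\le C(1+|x-\xi_j|)^{-2}\ \text{ on }\mathcal C_j,\qquad |u|+|h|\le Cd^{-2}\ \text{ on }\Sigma\setminus\bigcup\mathcal C_j.\tag{4.8}$$

*Step 2: the dipoles.* Write $u=u_1+u_2$ with $u_1=\sum G_d[h\mathbf 1_{\mathcal C_j}]$, and let $K=\operatorname{supp}\nabla\chi$. For $Y=(x,z)\in K$ and $X'\in\mathcal C_j$ we have $|Y-X'/d|\ge\frac13$. In that region $\Gamma$ is smooth and decays exponentially with its derivatives. For a bottom pole, Taylor's formula gives
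$$d\,G_d(dY,X')=z'\,\Pi(x-x_j,z)+O\Big(\frac{1+|x'-\xi_j|}{d}\,e^{-|x-x_j|}\Big),$$
and this expansion may be differentiated once in $Y$. For a lid pole the main term is $(D-z')\Pi(x-x_j,\pi-z)$.

On $\mathcal C_j$ we have $|h-h_j|\le C\min\{d^{-1},(1+|x-\xi_j|)^{-2}\}$. Hence the moments of $h\mathbf 1_{\mathcal C_j}$ converge uniformly to those in (4.3). By (4.8), the remainder contributes $O(d^{-1}\log d)\,e^{-|x-x_j|}$. Summing over $j$, we obtain
$$d\,u_1(d\,\cdot)=mv+o(1)\quad\text{in }C^1(K).\tag{4.9}$$
The gradient of $v$ is uniformly bounded on $K$, so $\int_{dK}|\nabla u_1|^2=O(d^{-2})$.

*Step 3: the remainder.* By (4.1) and (4.8), $|u_2|+|\Delta u_2|\le Cd^{-2}$ in $S$, and $u_2$ is harmonic outside $\Sigma$. Therefore
$$|\nabla u_2|\le\frac{Cd^{-2}}{1+\operatorname{dist}(X,\partial S)},\qquad \int_{dK}|\nabla u_2|^2=O(d^{-3}).$$
The set $dK$ does not meet any $\mathcal C_j$. So $F(z,u)=O(d^{-4})$ on $dK\cap\Sigma$, and $F(z,u)=0$ outside $\Sigma$.

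Since $|\nabla\chi_d|\le C/d$, the terms of $\mathcal J_\chi$ that contain $u_2$ or $F$ are $O(d^{-7/2})$. By (4.9), the other terms equal $d^{-3}(m^2\mathcal F_\chi+o(1))$. ∎

### 4.4. Proof of Theorem 1.2

By (4.5), $|u|+|\Delta u|\le C_1\varepsilon+O(1/d)$, with $C_1$ independent of $\varepsilon$. Local elliptic estimates give a bound of the same form for $|\nabla u|$. We fix $\varepsilon$ so small that $|u|<r$ and $|\nabla u|\le\delta$ for all large $d$.

*Existence.* Fix $d$ so large that the error in Proposition 4.2 is less than $m^2\nu/3$. By the last assertion of Proposition 4.1, we can choose $\kappa\le d^{-3}$ so that replacing $f_0$ by $f$ changes each $d^3\mathcal J_\chi$ by less than $m^2\nu/3$. These choices do not depend on $w$.

The continuous functions $\mathcal J_{\chi_i^-}$, $\mathcal J_{\chi_i^+}$ and $\mathcal J_{\chi_i^0}$ of $\mathbf s$ now have the signs (2.2) on the faces of the parameter cube. By the Poincaré–Miranda theorem they have a common zero.

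At this zero, apply (4.7). The cuts $\chi_i^0$ show that the multipliers of the caps vanish. Next use the cuts $\chi_1^-,\chi_1^+,\dots,\chi_n^-,\chi_n^+,1$ in this order. Each adds exactly one pole that is not a cap, so all the $\lambda_j$ vanish. Thus $u^w:=u$ solves (1.5).

*Decay.* Applying (3.1) in both layers gives
$$\int_0^DQy^2\le\Big(1-\frac\varepsilon{a_1}\Big)\int_0^Dy'^2\qquad\text{for }y\in H_0^1(0,D).$$
After decreasing $\kappa$, the principal eigenvalue $\mu$ of $-\partial_z^2-f_u(z,0)$ is therefore positive. The function $I(x)=\int_0^Du^2\,dz$ tends to zero at infinity. For large $|x|$,
$$I''\ge2\int_0^D\big(u_z^2-uf(z,u)\big)\,dz\ge\mu I .$$
So $I$ decays exponentially. By elliptic estimates, so do $u$ and $\nabla u$.

*Recovery of the word.* By (4.4) and (4.5), $u^w=\sum U_j+O(1/d)$ on $\Sigma$. Consider the set of points of $\Sigma$ where $|u^w|\ge\frac\ell2\max_{\Sigma_0}|U|$. There is $R_0$, independent of $d$ and $w$, such that for large $d$ this set lies within distance $R_0$ of the points $dY_j$ and comes within distance $R_0$ of each of them. We may assume that $d$ was fixed this large, and with $d>4R_0$.

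A horizontal translation or reflection taking $u^w$ to $u^{w'}$ then matches the rescaled poles on each wall, up to an error $2R_0$. It preserves or reverses their order accordingly. If $w_i=1$, some lid pole has abscissa within $d$ of $db_i$. If $w_i=0$, none has abscissa within $4d$ of $db_i$. This proves i) and ii). ∎

## 5. The Euler equations and further remarks

### 5.1. Proof of Theorem 1.1

Multiplying lengths and pressure by a constant, and velocities by its square root, preserves (1.1) and (1.4). So we may take $D,Q,r,\kappa$ from Theorem 1.2, applied with $\delta/2$.

Let $\rho\in C^2([-1,D+1])$ be close to $1$, and put $\Psi(z)=\int_0^z\sqrt\rho$. For $z\in[0,D]$ and $|u|\le r$, define $\zeta$ by $\Psi(\zeta)=\Psi(z)-u$, and set
$$f(z,u)=\Psi''(\zeta)-\Psi''(z)-\frac{g\,\rho'(\zeta)}{c^2\sqrt{\rho(\zeta)}}\,(z-\zeta).$$
Then $f(z,0)=0$, and $f$ depends continuously in $C^1$ on $(\rho,c)\in C^2\times(0,\infty)$. For
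$$\rho_\sigma(z)=\exp\Big(-\sigma\int_0^z(Q+\sigma)\Big),\qquad c_\sigma=\sqrt{g\sigma},$$
we have $\rho_\sigma'<0$. As $\sigma\to0^+$, $\rho_\sigma\to1$ in $C^2$ and $f\to Q(z-u)u$ in $C^1$.

Fix a small $\sigma$, and let $\mathcal O$ be a small neighbourhood of $(\rho_\sigma,c_\sigma)$. We extend $\rho-\rho_\sigma$ from $[0,D]$ by a bounded extension operator. Theorem 1.2 then applies throughout $\mathcal O$.

For $y=\sqrt\rho\,\eta\in H_0^1(0,D)$, an integration by parts gives
$$\int\big(y'^2-f_u(z,0)y^2\big)=\int\Big(\rho\,\eta'^2-\frac g{c^2}|\rho'|\eta^2\Big).$$
So the positivity of the principal eigenvalue gives (1.4).

Now take $u=u^w$, regard $\zeta$ as a function of $(x,z)$, and put $\psi=\Psi(\zeta)$. Equation (1.5) becomes
$$c^2\sqrt{\rho(\zeta)}\,\Delta\psi=\rho'(\zeta)\Big(\frac{c^2}2-g(z-\zeta)\Big).\tag{5.1}$$
Since $\sqrt{\rho(\zeta)}\,\nabla\zeta=\sqrt{\rho(z)}\,\mathbf e_2-\nabla u$, we have $|\nabla\zeta-\mathbf e_2|\le\delta$ when $\sigma$ and $\mathcal O$ are small. Also $\zeta=z$ on the walls. Hence $0\le\zeta\le D$, and only the values of $\rho$ on $[0,D]$ are used. Define
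$$\varrho=\rho(\zeta),\qquad \mathbf v=c\,(-\zeta_z,\zeta_x),\qquad P=\frac{c^2}2\big(\varrho-|\nabla\psi|^2\big)-g\varrho\,(z-\zeta)-g\int_0^\zeta\rho .$$
The two conservation laws and the wall condition in (1.1) are immediate. The momentum equation follows from (5.1) and the identity
$$\varrho(\mathbf v\cdot\nabla)\mathbf v=c^2\Big(\tfrac12\nabla|\nabla\psi|^2-\Delta\psi\,\nabla\psi\Big).$$
Together with the decay of $u$ and $\nabla u$, this proves i). Since $\rho$ is strictly decreasing, $\varrho$ determines $\zeta$ and hence $u$. So ii) and iii) follow from Theorem 1.2. ∎

### 5.2. Further remarks

**Remark 1.** The estimates do not depend on the length of the word. Given a sequence in $\{0,1\}^{\mathbb Z}$, apply Theorem 1.2 to its truncations, translate the hump of index $0$ to the origin, and take a locally convergent subsequence. The approximation $u=\sum U_j+O(1/d)$ passes to the limit, so the sequence can be read from the limiting solution up to a shift. Each $(\rho,c)\in\mathcal O$ therefore also carries uncountably many bounded steady flows, distinct up to translation.

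**Remark 2.** For (1.2), a non-monotone buoyancy frequency is needed to produce a change of sign. Suppose that $Q\in C^1$ is nonincreasing and that $-\partial_z^2-Q$ has a positive principal eigenvalue. Testing with $u^-=\min(u,0)$ gives $\int|\nabla u^-|^2\le\int Q(z)(u^-)^2$ for every decaying solution, so $u\ge0$. The nondecreasing case follows by reflection. We do not know whether asymmetric waves exist when $N$ has a single interior maximum. Our results do not address free surfaces or the stability of the waves.

## 6. Appendix

*Proof of Lemma 3.1.* The potential $-q$ has the wrong sign for a pointwise maximum principle. We use instead a positive supersolution on the cross-section, multiplied by a function of $x$. Barriers of this product form are used, with exponential weights, in [25].

On $\Sigma_0$ we have $G[q\phi]=(1-\varepsilon/a_1)\phi$ and $G[1]\le z\le\phi$. Put $p=\phi+t$ and $\mathcal Ky=G[(q+\tau)y]$. For small $t,\tau>0$ there is $\vartheta<1$ such that $\mathcal Kp\le\vartheta p$. Since $\mathcal K$ is positive and $p\ge t$, this proves i).

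For $\Lambda\ge1$, let $\omega_\Lambda(x)=(1+|x|/\Lambda)^{-2}$. On $\Sigma_0\times\Sigma_0$ we have $G\le|x-x'|^{-2}$. We split the integral defining $\mathcal K(p\,\omega_\Lambda)$ into three parts.

- Where $|x-x'|\le\sqrt\Lambda$, we have $\omega_\Lambda(x')\le(1+\Lambda^{-1/2})^2\omega_\Lambda(x)$. This part is at most $\vartheta(1+\Lambda^{-1/2})^2p\,\omega_\Lambda(x)$.
- Where $\sqrt\Lambda<|x-x'|\le(\Lambda+|x|)/2$, we have $\omega_\Lambda(x')\le4\omega_\Lambda(x)$. This part is at most $C\Lambda^{-1/2}\omega_\Lambda(x)$.
- The remaining part is at most $C(\Lambda+|x|)^{-2}\int\omega_\Lambda\le C\Lambda^{-1}\omega_\Lambda(x)$.

For a fixed large $\Lambda$, it follows that $\mathcal K(p\,\omega_\Lambda)\le\vartheta'p\,\omega_\Lambda$ for some $\vartheta'\in(\vartheta,1)$.

Let $\widetilde\omega$ be the sum of the translates of $\omega_\Lambda$ that correspond to those in $\omega$. Then $\omega\le\widetilde\omega\le\Lambda^2\omega$. The function $\Omega=p(\widetilde\omega+M)$ satisfies $\mathcal K\Omega\le\vartheta'\Omega$ and $G[\omega]+M\le C\Omega$. Iterating the inequality for $y$ gives
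$$y\le\mathcal K^ky+\frac{C\,\Omega}{1-\vartheta'}\qquad\text{for every }k .$$
By i), $\mathcal K^ky\to0$ uniformly. This proves ii). ∎
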